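\documentclass[twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{claim}[theorem]{}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\NB}{\mathfrak{B}}
\newcommand{\bq}{\mathfrak{q}}
\newcommand{\tq}{\widetilde{\mathfrak{q}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Vect}{\mathbf{Vec}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\gr}{gr}
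\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tet}{Tet}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}
\title[Pointed finite tensor categories in positive characteristic]{Pointed Finite Tensor Categories over Abelian Groups in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 18M05; Secondary 16T05, 16E40}

\begin{abstract}
We prove that a pointed finite tensor category whose simple objects form an abelian group is the category of modules over a Nichols algebra, provided that its Frobenius-Perron dimension is not divisible by the characteristic of the base field. No other prime and no associator is excluded, and the classification is the same as in characteristic zero. Examples show that the condition on the dimension is needed.
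\end{abstract}
\keywords{Finite Tensor Categories, Quasi-bialgebras, Nichols Algebras, Weyl Groupoid, Positive Characteristic.}
\maketitle
\tableofcontents

\section*{Introduction}

Let $\cC$ be a finite tensor category over an algebraically closed field $\Bbbk$ of characteristic $p\geq 0$, and assume that $\cC$ is pointed (i.e. its simple objects are invertible). The simple objects form a group $G$ and span a fusion subcategory $\cC_0=\Vect_G^\omega$. Our goal (see Theorem \ref{teo:main}) is to show that, if $G$ is abelian and $p\nmid\FPdim\cC$, then $\cC$ is tensor equivalent to the category of modules in $\cC_0$ over the Nichols algebra of an object of the center of $\cC_0$. In fact it suffices that the elements $g\in G$ with $\Ext^1(\one,g)\neq 0$ commute with each other.

The classification of pointed finite tensor categories was proposed by Etingof and Gelaki. The theorem settles it over abelian groups in every characteristic which does not divide the dimension. In characteristic zero, it was obtained for $G$ of prime order in \cite{EG}, for cyclic groups of restricted order in \cite{An1}, and for coradically graded categories over abelian groups in \cite{HLYY}; see also \cite{AGa}. In positive characteristic the closest result is \cite[Theorem 1.2]{X1}. It concerns Hopf algebras over groups of odd order, and leaves out a finite set of primes depending on the group. We do not treat the case where the elements $g$ above fail to commute.

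Here is the plan of the paper. In Section \ref{sec:1} we consider local quasi-bialgebras in a braided category. Theorem \ref{teo:reconstruction} describes $\cC$ by means of one of them, say $A$, living in the center of $\cC_0$.

In Section \ref{sec:2} we attach a bicomplex to a braided Hopf algebra. By Theorem \ref{teo:twisting}, $A$ is a twist of $\gr A$ as soon as the third cohomology of this bicomplex vanishes for $\gr A$.

Section \ref{sec:3} contains the central step, Theorem \ref{teo:diagonal}, which gives this vanishing for Nichols algebras of diagonal type. We use reflections to reduce the problem to quantum Serre relations and powers of generators. Thus no presentation of the Nichols algebra in characteristic $p$ is required.

In Section \ref{sec:4} we extend the vanishing to all associators, see Theorem \ref{teo:abelian}.

In Section \ref{sec:5} we prove Theorem \ref{teo:main}. As a consequence, our categories are generated by objects of length two, there are finitely many of each dimension, and they correspond bijectively to the complex ones, see Corollary \ref{coro:main}.

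In Section \ref{sec:6} we show that the theorem can fail when $p$ divides either $|G|$ or $\FPdim\cC/|G|$.

\section*{Preliminaries}

For tensor categories we follow \cite{EGNO}, and for Nichols algebras \cite{HS}. We write $\cC(X,Y)$ for the space of morphisms and omit associativity constraints. The symbol $\cB$ denotes a semisimple braided tensor category over $\Bbbk$ with braiding $c$. Tensor powers of an algebra or a coalgebra in $\cB$ carry the braided tensor product structure. An object is \emph{transparent} if its double braiding with every object is the identity.

A \emph{pre-Nichols algebra} of $V\in\cB$ is a graded bialgebra $R=\one\oplus V\oplus\cdots$ generated by $V$. It is the Nichols algebra $\NB(V)$ if and only if its object of primitives $\mathcal{P}(R)$ equals $V$.

An object $X$ of the center $\cZ(\Vect_G^\omega)$ comes with a half-braiding $c_{Y,X}:Y\otimes X\to X\otimes Y$, for $Y\in\Vect_G^\omega$. By $\dim X$ we mean the dimension of the underlying vector space. We say that $X$ has \emph{abelian support} if the elements $g$ with $X_g\neq 0$ commute. Recall that $\cZ(\Vect_G^\omega)$ is semisimple when $p\nmid|G|$. For $p=0$, conditions of the form $p\nmid n$ are void.

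\section{Quasi-bialgebras}\label{sec:1}

Let $A$ be an algebra in $\cB$. A morphism $\one\to A^{\otimes n}$ will be called an \emph{element} of $A^{\otimes n}$. Elements form an ordinary algebra.

\begin{definition}
A \textbf{quasi-bialgebra} in $\cB$ is an algebra $A$ with algebra maps $\Delta:A\to A\otimes A$ and $\varepsilon:A\to\one$ and an invertible element $\Phi$ of $A^{\otimes3}$ such that $\varepsilon$ is a counit for $\Delta$, applying $\varepsilon$ to any leg of $\Phi$ gives $1$, and
\begin{gather}
(\id\otimes\Delta)\Delta\cdot\Phi=\Phi\cdot(\Delta\otimes\id)\Delta,\label{eq:coass}\\
(\id\otimes\id\otimes\Delta)(\Phi)\cdot(\Delta\otimes\id\otimes\id)(\Phi)=(1\otimes\Phi)\cdot(\id\otimes\Delta\otimes\id)(\Phi)\cdot(\Phi\otimes1).\label{eq:pentagon}
\end{gather}
It is \textbf{local} if $I:=\ker\varepsilon$ is nilpotent. Let $J$ be an invertible element of $A\otimes A$ such that $J-1$ lies in $I\otimes I$. The \textbf{twist} of $A$ by $J$ is the same algebra endowed with
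\begin{equation*}
\Delta^J:=J\cdot\Delta\cdot J^{-1},\qquad
\Phi^J:=(1\otimes J)\cdot(\id\otimes\Delta)(J)\cdot\Phi\cdot(\Delta\otimes\id)(J^{-1})\cdot(J^{-1}\otimes1).
\end{equation*}
\end{definition}

\begin{claim}\label{claim:modules}
Since the braiding with $\one$ is trivial, the computations of \cite{Dr} apply to elements without change. Thus a twist of a quasi-bialgebra is a quasi-bialgebra, and twists can be composed and inverted. The category $\cB_A$ of right $A$-modules is monoidal, with associativity constraint given by the action of $\Phi^{-1}$. If $\cB=\cZ(\cC_0)$, the same holds for the category $(\cC_0)_A$ of right $A$-modules in $\cC_0$. Twisting does not change these categories up to tensor equivalence.

Let $A$ be local and set $\gr A:=\bigoplus_n I^n/I^{n+1}$. We have $\Delta(I)\subseteq I\otimes A+A\otimes I$, so that $\Delta$ is filtered, and $\Phi-1$ lies in $I^{\otimes 3}$. Hence $\gr A$ is a bialgebra, and so a pre-Nichols algebra of $I/I^2$.
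\end{claim}

The next result is a categorical counterpart of \cite[Theorem I]{ABM}, which deals with Hopf algebras.

\begin{theorem}\label{teo:reconstruction}
Let $\cC$ be a pointed finite tensor category with $\cC_0=\Vect_G^\omega$ and $p\nmid|G|$. Then there is a local quasi-bialgebra $A$ in $\cB:=\cZ(\cC_0)$ such that $\cC\simeq(\cC_0)_A$ as tensor categories. Moreover $\FPdim\cC=|G|\dim A$, and $(I/I^2)_g\neq0$ if and only if $\Ext^1_\cC(\one,g)\neq0$.
\end{theorem}

\begin{proof}
Let $\cC'$ be the category of objects $X\in\cC$ endowed with a half-braiding $c_{Y,X}$ defined for $Y\in\cC_0$. It is the equivariantization of $\cC$ under the conjugation action of $G$. Hence it is a finite tensor category containing $\cB$. Half-braidings preserve socles, so every simple object of $\cC'$ lies in $\cB$. For $Y\in\cB$ and $X\in\cC'$, the maps $c_{Y,X}$ are morphisms in $\cC'$. They are natural, satisfy both hexagon identities and extend the braiding of $\cB$.

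Let $\pi:P\to\one$ be the projective cover in $\cC'$. Define $F:\cC'\to\cB$ by
\begin{equation*}
\cB(Y,FX)=\cC'(Y\otimes P,X),
\end{equation*}
with evaluation $\mathrm{ev}:FX\otimes P\to X$. This is an exact functor of left $\cB$-module categories. Since $\cB$ is semisimple, $\pi$ identifies $FY$ with $Y$ for $Y\in\cB$. Every object of $\cC'$ is a quotient of some $Y\otimes P$. By \cite[Theorem 7.10.1]{EGNO}, $A:=FP$ is an algebra and $F$ induces an equivalence $\cC'\simeq\cB_A$. The algebra map $\varepsilon:=F\pi$ has nilpotent kernel, because this kernel acts by zero on all simple modules.

The map $(\pi\otimes\id,\id\otimes\pi):P\otimes P\to P\times_\one P$ is onto. So there is $\tau:P\to P\otimes P$ with $(\pi\otimes\id)\tau=\id=(\id\otimes\pi)\tau$. Let $\xi_{X,X'}:FX\otimes FX'\to F(X\otimes X')$ correspond to
\begin{equation*}
(\mathrm{ev}\otimes\mathrm{ev})(\id\otimes c_{FX',P}\otimes\id)(\id\otimes\id\otimes\tau):FX\otimes FX'\otimes P\to X\otimes X'.
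\end{equation*}
It is natural, and it is the identity if $X$ or $X'$ is $\one$. For $Y\in\cB$ we have
\begin{equation}\label{eq:xi}
\xi_{Y\otimes X,X'}=\id_Y\otimes\xi_{X,X'},\qquad
\xi_{X,Y\otimes X'}(c_{Y,FX}\otimes\id)=F(c_{Y,X}\otimes\id)(\id_Y\otimes\xi_{X,X'}).
\end{equation}
The second equality is the naturality of $c_{Y,-}$ with respect to $\mathrm{ev}$. By the first one, $\xi_{X,X'}$ is invertible for $X\in\cB$. By induction on the length, it is invertible for all $X$.

Fix $W\in\cB$ and consider a family of morphisms $M_1\otimes\cdots\otimes M_n\otimes W\to M_1\otimes\cdots\otimes M_n$, natural in the modules $M_i\in\cB_A$. Call it \emph{compatible} if replacing $M_i$ by $Y\otimes M_i$ amounts to tensoring on the left by $Y$ and conjugating by $c_{Y,M_1\otimes\cdots\otimes M_{i-1}}$. Such a family is the action of a unique morphism $W\to A^{\otimes n}$, namely its value on $1\otimes\cdots\otimes1$ for $M_i=A$. To see this, apply naturality to the module maps $M_i\otimes A\to M_i$, which are split in $\cB$ by the unit.

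Use $\xi$ to transport the action of $A$ on $F(X\otimes X')$ and the associativity constraint of $\cC'$. By \eqref{eq:xi} we get compatible families, hence morphisms $\Delta:A\to A\otimes A$ and $\Phi^{-1}:\one\to A^{\otimes3}$. By uniqueness, the module axioms say that $\Delta$ is an algebra map, and the $A$-linearity of the constraint is \eqref{eq:coass}. The pentagon axiom is \eqref{eq:pentagon}, and the unit axioms give the conditions on $\varepsilon$. Thus $A$ is a local quasi-bialgebra, and $\cC'\simeq\cB_A$ is a tensor equivalence which fixes $\cB$ and respects the maps $c_{Y,X}$.

The categories $\cC$ and $\cC_0$ are recovered from $\cC'$ and $\cB$ by de-equivariantization, i.e. as modules over the algebra of functions on $G$, regarded in $\Rep G\subseteq\cB$. Therefore $\cC\simeq(\cC_0)_A$. In this category the projective cover of $g$ is $g\otimes A$, with radical $g\otimes I$. The last two assertions follow.
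\end{proof}

\section{Twisting}\label{sec:2}

\begin{claim}\label{claim:complex}
Let $R$ be a Hopf algebra in $\cB$ and let $X\in\cB$ be transparent. We recall the bicomplex of \cite{GS}, see \cite{AKM} for the braided case. We keep its terms with no input or no output.

Let $\Tet(R)$ be the category of Hopf bimodules over $R$. The terms $P_a=R^{\otimes(a+2)}$ of the bar resolution of $R$ are Hopf bimodules, with the outer actions and the diagonal coactions. So are the terms $I^b=R^{\otimes(b+2)}$ of the cobar resolution, with the diagonal actions and the outer coactions. For $a,b\geq0$ set
\begin{equation*}
C^{a,b}(R,X):=\Tet(R)(X\otimes P_a,I^b)\cong\cB(X\otimes R^{\otimes a},R^{\otimes b}).
\end{equation*}
This is a bicosimplicial vector space. For $X=\one$, its two differentials are
\begin{align*}
\partial f&=\Delta^{(b)}\cdot f+\sum_{i=1}^{a}(-1)^i f m_{[i]}+(-1)^{a+1}f\cdot\Delta^{(b)},\\
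df&=(m^{(a)}\otimes f)\Delta_{R^{\otimes a}}+\sum_{i=1}^{b}(-1)^i\Delta_{[i]}f+(-1)^{b+1}(f\otimes m^{(a)})\Delta_{R^{\otimes a}}.
\end{align*}
Here $m^{(a)}:R^{\otimes a}\to R$ and $\Delta^{(b)}:R\to R^{\otimes b}$ are the iterated structure maps, $[i]$ indicates the position, and the dot is the product of $R^{\otimes b}$. In general one also moves $X$ by the braiding.

Denote by $\rH^n(R,X)$ the cohomology for the total differential $\partial+(-1)^ad$, and set $\rH^n(R):=\rH^n(R,\one)$. It can be computed with normalized cochains. These are identified with the morphisms $X\otimes R_+^{\otimes a}\to R_+^{\otimes b}$, where $R_+:=\ker\varepsilon$.
\end{claim}

For ordinary Hopf algebras the following is due to Taillefer \cite{Ta}.

\begin{proposition}\label{pro:Ext}
$\rH^n(R,X)$ is isomorphic to $\Ext^n(X,\one)$ in the category of Yetter-Drinfeld modules over $R$ in $\cB$, where $X$ and $\one$ have trivial action and coaction.
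\end{proposition}

\begin{proof}
The forgetful functor from $\Tet(R)$ to bimodules is exact, and so is its right adjoint $N\mapsto R\otimes N\otimes R$. Hence $\Ext^i_{\Tet(R)}(X\otimes P_a,I^b)$ is the corresponding extension group of the bimodules $X\otimes P_a$ and $R^{\otimes b}$. It vanishes for $i>0$, as $X\otimes P_a$ is a free bimodule and $\cB$ is semisimple. Thus the bicomplex computes $\Ext^n_{\Tet(R)}(X\otimes R,R)$. By \cite{BD}, taking coinvariants is an equivalence from $\Tet(R)$ to Yetter-Drinfeld modules. It sends $X\otimes R$ to $X$ and $R$ to $\one$.
\end{proof}

Removing an associator one degree at a time is the method of \cite[Proposition 2.3]{EG} and, in the braided setting, of \cite[Theorem 3.2]{AAM}. We apply it to the product, the coproduct and the associator together.

\begin{theorem}\label{teo:twisting}
Let $A$ be a local quasi-bialgebra in $\cB$ and set $R:=\gr A$. If $\rH^3(R)=0$, then $A$ is isomorphic to a twist of $R$.
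\end{theorem}

\begin{proof}
Split the $I$-adic filtration in $\cB$, using the unit in degree zero. Then $A=R$ as objects and
\begin{equation*}
m_A=m+\sum_{s>0}m_s,\qquad\Delta_A=\Delta+\sum_{s>0}\Delta_s,\qquad\Phi=1+\sum_{s>0}\Phi_s.
\end{equation*}
Here $m,\Delta$ are the structure maps of $R$, and $m_s,\Delta_s,\Phi_s$ are normalized cochains which raise the degree by $s$. Let $s$ be minimal such that one of them is not zero. Take the part of degree $s$ in the associativity of $m_A$, in the multiplicativity of $\Delta_A$, in \eqref{eq:coass} and in \eqref{eq:pentagon}. We obtain
\begin{equation*}
\partial m_s=0,\qquad dm_s+\partial\Delta_s=0,\qquad d\Delta_s+\partial\Phi_s=0,\qquad d\Phi_s=0.
\end{equation*}
So $m_s+\Delta_s-\Phi_s$ is a total $3$-cocycle of degree $s$. The differentials preserve the degree, and $C^{2,0}$ has no component of positive degree. Hence there are normalized cochains $f\in C^{1,1}$ and $j\in C^{0,2}$ of degree $s$ with
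\begin{equation*}
m_s=\partial f,\qquad\Delta_s=\partial j-df,\qquad\Phi_s=-dj.
\end{equation*}
Transport the structure of $A$ along the isomorphism $\id+f$, and then twist by $1+j$. The components of degree less than $s$ do not change. Those of degree $s$ become
\begin{equation*}
m_s-\partial f=0,\qquad\Delta_s+df-\partial j=0,\qquad\Phi_s+dj=0.
\end{equation*}
Since $R$ has finitely many non-zero components, after finitely many steps we reach $R$ itself.
\end{proof}

\section{Diagonal case}\label{sec:3}

Let $\Lambda:=\Z^\theta$, and let $\bq$ be a bicharacter on $\Lambda$ whose values are roots of unity in $\Bbbk$. Denote by $\Vect_\Lambda^\bq$ the category of $\Lambda$-graded spaces braided by $\bq$, and by $\Bbbk_\mu$ its simple object of degree $\mu$. Set
\begin{gather*}
Q(\mu):=\bq(\mu,\mu),\qquad\tq(\mu,\nu):=\bq(\mu,\nu)\bq(\nu,\mu),\\
\Rad:=\{\delta\in\Lambda\mid Q(\delta)=1,\ \tq(\delta,-)=1\}.
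\end{gather*}
For $\delta\in\Rad$, the object $\Bbbk_\delta$ is transparent and $Q(\mu+\delta)=Q(\mu)$ for every $\mu$.

Given an ordered basis $E=(\beta_1,\dots,\beta_\theta)$ of $\Lambda$, let $B_E$ be the Nichols algebra with generators $x_i$ of degree $\beta_i$. We write $B_\bq$ when $E$ is the standard basis. For $l\neq i$ set
\begin{equation*}
m_{il}:=\min\{r\in\N_0\mid(r+1)_{Q(\beta_i)}\,(1-Q(\beta_i)^r\tq(\beta_i,\beta_l))=0\},
\end{equation*}
where $(r+1)_q=1+q+\dots+q^r$. The \emph{reflection} at $i$ replaces $\beta_i$ by $-\beta_i$ and $\beta_l$ by $\beta_l+m_{il}\beta_i$. It changes only the $i$-th coordinate of a vector. A basis is \emph{admissible} if it is obtained from the standard one by reflections. The members of admissible bases are called \emph{roots}.

\begin{claim}\label{claim:Weyl}
Assume that $B_\bq$ is finite-dimensional. We need the following facts, which hold over any field. For the first three see \cite[Chapters 9, 14 and 15]{HS}.
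\begin{itemize}
\item[(W1)] There are finitely many admissible bases $E$, and $\dim B_E=\dim B_\bq$ for each of them. The coordinates of a root in an admissible basis are all $\geq0$ or all $\leq0$.
\item[(W2)] Given an admissible basis and a set $S$ of indices, some sequence of reflections at indices in $S$ turns the set $\{\beta_i\mid i\in S\}$ into its opposite.
\item[(W3)] Conversely, for any $\bq$, if all reflections are defined and there are finitely many admissible bases, then the root system is finite and $\dim B_\bq$ is the product of the numbers $\dim\NB(\Bbbk_\beta)$ over the positive roots $\beta$.
\item[(W4)] Let $U_E$ be the Drinfeld double of \cite{He} attached to $B_E$. It is $\Lambda$-graded, with group-like elements $K_\mu,L_\mu$ for $\mu\in\Lambda$. If $E'$ is a reflection of an admissible basis $E$, there is a $\Lambda$-graded algebra isomorphism $U_{E'}\to U_E$ fixing all $K_\mu$ and $L_\mu$. This is the Lusztig isomorphism of \cite[Section 6]{He}.
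\end{itemize}
\end{claim}

\emph{In the rest of this section $B_\bq$ is finite-dimensional and $p\nmid\dim B_\bq$.} Then
\begin{equation}\label{eq:roots}
Q(\beta)\neq1\qquad\text{for every root }\beta.
\end{equation}
Indeed $B_E$ is free over $\NB(\Bbbk x_i)$, and the dimension of the latter is $p$ or infinite when $Q(\beta_i)=1$. Denote by $N_i$ the order of $Q(\beta_i)$, and by $T_n(E)\subseteq\Lambda$ the set of degrees occurring in $\Tor_n^{B_E}(\Bbbk,\Bbbk)$. Thus $T_0(E)=\{0\}$ and $T_1(E)=\{\beta_1,\dots,\beta_\theta\}$. The elements of $T_n(E)$ have non-negative coordinates with sum at least $n$.

\begin{lemma}\label{lem:degrees}
Let $E$ be admissible and let $i\neq l$.
\begin{enumerate}
\item $T_2(E)\cap\Z\beta_i=\{N_i\beta_i\}$ and $T_3(E)\cap\Z\beta_i=\{(N_i+1)\beta_i\}$.
\item If $\beta_l+k\beta_i\in T_2(E)$, then $k=m_{il}+1<N_i$ and $\tq(\beta_i,\beta_l)=Q(\beta_i)^{1-k}$.
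\end{enumerate}
\end{lemma}

\begin{proof}
In degrees belonging to $\Z\beta_i$, the bar complex of $B_E$ is that of $\Bbbk[x_i]/(x_i^{N_i})$. This gives (1).

The space $\Tor_2$ is the space of minimal relations. In degrees belonging to $\beta_l+\Z\beta_i$, the tensor algebra has as a basis the elements $((\ad_cx_i)^rx_l)\,x_i^t$. Those with $r\leq m_{il}$ and $t<N_i$ form a basis of the same part of $B_E$. Hence the relations in these degrees follow from $x_i^{N_i}$ and $(\ad_cx_i)^{m_{il}+1}x_l$. If $m_{il}+1=N_i$, the second one is a linear combination of $x_i^{N_i}x_l$ and $x_lx_i^{N_i}$, and so it is not minimal. Now (2) follows from the definition of $m_{il}$.
\end{proof}

\begin{lemma}\label{lem:Serre}
Let $E$ be admissible, let $i,l,j$ be distinct and let $\mu=\beta_l+k\beta_i\in T_2(E)$. Then $\mu-\beta_j\notin\Rad$.
\end{lemma}

\begin{proof}
We use the Serre case of \cite[Proposition 6.2]{AKM}, which reads as follows. Consider a complex Yetter-Drinfeld module over an abelian group, with a basis of eigenvectors of types $(g_t,\chi_t)$, whose Nichols algebra has a finite root system. If $\chi_i(g_i)^{m_{il}+1}\neq1$, then $(g_i^{m_{il}+1}g_l,\chi_i^{m_{il}+1}\chi_l)\neq(g_t,\chi_t)$ for every $t$.

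Suppose that $\delta:=\mu-\beta_j\in\Rad$. The values of $\bq$ form a finite cyclic group, say of order $e$. Embed it in $\C^\times$. By \eqref{eq:roots}, $m_{il}$ is the least $r$ such that $Q(\beta_i)^{r+1}=1$ or $Q(\beta_i)^r\tq(\beta_i,\beta_l)=1$, and likewise in every admissible basis. So the admissible bases are the same over $\Bbbk$ and over $\C$. By (W1) and (W3), the complex Nichols algebra has a finite root system.

We have $\Lambda=\Lambda'\oplus\Z\delta$, where $\Lambda'$ is spanned by the $\beta_t$ with $t\neq j$. Let $\pi$ be the projection onto $\Lambda'$. The bicharacter $\bq':=\bq(\pi-,\pi-)$ has the same $Q$ and $\tq$ as $\bq$, hence the same roots. Realize it over the group $\Lambda'/e\Lambda'$ by $g_t:=\pi\beta_t$ and $\chi_t:=\bq(-,\pi\beta_t)$. Since $\pi\mu=\pi\beta_j$, we get $(g_i^kg_l,\chi_i^k\chi_l)=(g_j,\chi_j)$. By Lemma \ref{lem:degrees}(2), this contradicts the result just quoted.
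\end{proof}

\begin{proposition}\label{pro:bound}
Let $\delta\in\Rad$ be such that $\rH^3(B_\bq,\Bbbk_\delta)\neq0$. Then, for every admissible basis $E$,
\begin{equation}\label{eq:bound}
\delta\ \text{ or }\ -\delta\ \text{ belongs to }\ T_3(E)\cup\big(T_2(E)-T_1(E)\big).
\end{equation}
\end{proposition}

\begin{proof}
Yetter-Drinfeld modules over $B_E$ in $\Vect_\Lambda^\bq$ are the $\Lambda$-graded $U_E$-modules on which $K_\mu$ and $L_\mu$ act in degree $\nu$ by $\bq(\mu,\nu)$ and $\bq(\nu,\mu)^{-1}$. The isomorphism in (W4) identifies these categories for $E$ and $E'$, and it preserves the one-dimensional modules $\Bbbk_\delta$ and $\Bbbk_0$. By Proposition \ref{pro:Ext}, $\rH^3(B_E,\Bbbk_\delta)\neq0$ for every admissible $E$.

Filter the normalized complex of $B_E$ by declaring that $f$ has level $n$ if it vanishes on inputs of total $\N_0$-degree less than $n$. The filtration is finite on each term. On inputs of degree $n$, the two outer terms of $\partial f$ vanish, and those of $df$ reduce to $1\otimes f$ and $\pm f\otimes1$. So the associated graded complex consists of the $\Lambda$-graded maps from $\Bbbk_\delta$ tensored with the reduced bar complex to the reduced cobar complex.

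The cobar complex is dual to the bar complex of the graded dual algebra of $B_E$. This algebra is the Nichols algebra of the transposed matrix, which is $B_E^{\mathrm{op}}$. Hence the $b$-th cohomology of the cobar complex has $T_b(E)$ as its set of degrees. We conclude that $\delta\in T_b(E)-T_a(E)$ for some $a,b$ with $a+b=3$.
\end{proof}

Reflections are used in a similar way in \cite[Chapter 15]{HS} to reduce generation in degree one to the Serre relations.

\begin{theorem}\label{teo:diagonal}
If $B_\bq$ is finite-dimensional and $p\nmid\dim B_\bq$, then $\rH^3(B_\bq,\Bbbk_\delta)=0$ for every $\delta\in\Rad$.
\end{theorem}

\begin{proof}
We show that no $\delta\in\Rad$ satisfies \eqref{eq:bound} for all admissible bases. Suppose that one does. The condition is symmetric, so we are free to change the sign of $\delta$. Call $\delta$ \emph{mixed} in $E$ if it has both a positive and a negative coordinate.

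First assume that $\delta$ is mixed in no admissible basis. Pass from the standard basis to its opposite, using (W2). Each step changes only one coordinate, so $\delta\in\Z\beta_i$ for some admissible $E$ and some $i$. Set $q:=Q(\beta_i)$. By \eqref{eq:bound} and Lemma \ref{lem:degrees}, up to sign there are two possibilities.
\begin{itemize}
\item $\delta=(N_i\pm1)\beta_i$. Then $Q(\delta)=q\neq1$.
\item $\delta=k\beta_i$, with $0<k<N_i$ and $\tq(\beta_i,\beta_l)=q^{1-k}$ for some $l$. Then $Q(\delta)\tq(\delta,\beta_l)=q^{k^2+k(1-k)}=q^k\neq1$.
\end{itemize}
Both contradict $\delta\in\Rad$.

Hence $\delta$ is mixed in some admissible basis. Whenever $\delta$ is mixed in $E$, \eqref{eq:bound} tells us that
\begin{equation}\label{eq:mixed}
\pm\delta=\mu-\beta_j\quad\text{with }\mu\in T_2(E)\text{ and with }\beta_j\text{ not occurring in }\mu.
\end{equation}
Fix such a basis, and choose the sign of $\delta$ so that $\delta=\mu-\beta_j$. Apply (W2) to the set $S$ of all indices other than $j$. Along this sequence of reflections the $j$-th coordinate of $\delta$ remains $-1$. The last basis has $j$-th member $\beta_j+\nu$, where $\nu$ is a non-negative combination of the $\beta_i$ with $i\in S$. Since $\delta=(\mu+\nu)-(\beta_j+\nu)$ and $\mu\neq0$, in that basis $\delta$ has a negative coordinate with index in $S$.

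Let $E$ now be the basis just before the first step at which such a negative coordinate appears, and let this step be the reflection at $i$. In $E$ we can write $\delta=\mu-\beta_j$, where $\mu$ is a non-negative combination of the $\beta_t$ with $t\in S$. We have $Q(\mu)=Q(\beta_j)\neq1$ by \eqref{eq:roots}, so $\mu\neq0$ and $\delta$ is mixed. As $\beta_j\notin T_2(E)$, \eqref{eq:mixed} forces $\mu\in T_2(E)$.

After the reflection at $i$, the coordinates $i$ and $j$ of $\delta$ are negative, and the others are those of $\mu$. If these others are all zero, then $\mu=N_i\beta_i$ by Lemma \ref{lem:degrees}(1). This gives $Q(\mu)=1$, which is false. Otherwise $\delta$ is mixed in the new basis and has two negative coordinates. By \eqref{eq:mixed}, it has only one positive coordinate, say the $l$-th, and this is equal to $1$. Hence $\mu=\beta_l+k\beta_i$ with $i,l,j$ distinct, contrary to Lemma \ref{lem:Serre}.
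\end{proof}

\section{Abelian support}\label{sec:4}

\begin{claim}\label{claim:center}
Let $\Gamma$ be a finite abelian group with $p\nmid|\Gamma|$, and let $\omega$ be a $3$-cocycle on $\Gamma$. We recall the usual description of $\cZ(\Vect_\Gamma^\omega)$.

A simple object $M$ is homogeneous, say of degree $g$. Its half-braiding is given by invertible operators $h_M$, for $h\in\Gamma$, which form an irreducible projective representation. We have
\begin{equation*}
h_Mh'_M=\psi(g,h,h')\,h'_Mh_M,
\end{equation*}
where $\psi$ is the alternating trilinear form obtained by antisymmetrizing $\omega$. If $\psi=1$, all simple objects are one-dimensional. In general $g_M$ is a scalar $t_M$, which is the ribbon twist of $M$. If $M'$ is simple of degree $g'$, the double braiding $c^2$ on $M\otimes M'$ is $g'_M\otimes g_{M'}$. It acts on a simple summand $N$ by the scalar $t_N/(t_Mt_{M'})$.

Let $V$ be a direct sum of invertible objects $V_1,\dots,V_\theta$ of $\cZ(\Vect_\Gamma^\omega)$. Choose a bicharacter $\bq$ on $\Lambda=\Z^\theta$, with values in the roots of unity, such that $Q$ gives the self-braidings of the tensor products of the $V_i$ and their inverses. By \cite[Section 3]{JS}, there is a braided tensor functor
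\begin{equation}\label{eq:Psi}
\Psi:\Vect_\Lambda^\bq\to\cZ(\Vect_\Gamma^\omega)
\end{equation}
sending the standard generators to the $V_i$. Then $\Psi(B_\bq)=\NB(V)$.
\end{claim}

\begin{lemma}\label{lem:simple}
Let $M$ be simple of degree $g$ and assume that $\NB(M)$ is finite-dimensional. Suppose that $\psi(g,h,h')$ has order $n\geq2$ for some $h,h'$. Then $t_M^6=1$, and $t_M^2=1$ if $n\geq3$.
\end{lemma}

\begin{proof}
The commutation rule for $h_M$ and $h'_M$ gives $\dim M\geq n$. Over the subgroup generated by $g$, the object $M$ is a sum of $\dim M$ copies of an invertible object with self-braiding $t_M$. Suppose that $t_M$ has order $N\geq3$. Then all the integers $m_{il}$ are equal to $N-2$, and they are not changed by reflections. By (W1), the Cartan matrix with off-diagonal entries $2-N$ is of finite type. So $N=3$ and $\dim M=2$.
\end{proof}

The next construction is used in \cite{AAH} for braidings of diagonal type.

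\begin{lemma}\label{lem:subquotient}
Let $M,M',M''\in\cZ(\Vect_\Gamma^\omega)$ be such that $B:=\NB(M\oplus M'\oplus M'')$ is finite-dimensional. Let $N$ be the image of $\id-c^2$ on $M\otimes M'$. Then $\NB(N\oplus M'')$ is finite-dimensional.
\end{lemma}

\begin{proof}
Grade $B$ by giving $M,M',M''$ the weights $-1,1,0$. Let $K$ be the largest subobject of $B_0$ such that $\Delta(K)\subseteq B\otimes B_{\geq0}$. Then $K$ is a subalgebra, and the component $\Delta_0:K\to B_0\otimes B_0$ of $\Delta$ is multiplicative.

By coassociativity, $\Delta^{(3)}(K)$ has no component in which the last factor has negative weight, and none in which the last two factors have negative total weight. Hence $\Delta_0(K)\subseteq K\otimes K$, and $K$ is a bialgebra.

Clearly $M''$ is primitive in $K$. The reduced coproduct of $B$ is injective in degree two, and its composition with $m(\id-c):M\otimes M'\to B$ is $(\id+c)(\id-c)=\id-c^2$. So the image of $m(\id-c)$ is isomorphic to $N$, lies in $K$ and is primitive for $\Delta_0$. The subalgebra of $K$ generated by $N\oplus M''$ is graded by the number of factors taken from $M\oplus M''$. Thus it is a finite-dimensional pre-Nichols algebra of $N\oplus M''$.
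\end{proof}

For $p=0$ the following statement is contained in \cite{HLYY}.

\begin{proposition}\label{pro:diagonal}
Let $V\in\cZ(\Vect_\Gamma^\omega)$ be such that $\NB(V)$ is finite-dimensional and the support of $V$ generates $\Gamma$. Then $\psi=1$.
\end{proposition}

\begin{proof}
Otherwise $V$ has simple summands $M_1,M_2,M_3$ whose degrees $g_1,g_2,g_3$ satisfy $\zeta:=\psi(g_1,g_2,g_3)\neq1$. These degrees are distinct. Set $e:=6$ if $\zeta=-1$ and $e:=2$ otherwise. By Lemma \ref{lem:simple}, $t_{M_i}^e=1$.

Let $\{i,j,l\}=\{1,2,3\}$, and let $N$ be a simple summand of $M_i\otimes M_j$ on which $c^2\neq\id$. By Lemma \ref{lem:subquotient}, $\NB(N\oplus M_l)$ is finite-dimensional. Since $\psi(g_ig_j,g_j,g_l)=\zeta^{\pm1}$, Lemma \ref{lem:simple} gives $t_N^e=1$. Therefore
\begin{equation}\label{eq:order}
(c^2)^e=\id\quad\text{on }M_i\otimes M_j.
\end{equation}
On the other hand, conjugation by $(g_l)_{M_i}\otimes\id$ multiplies $c^2$ by $\zeta^{\pm1}$. Hence $\zeta^e=1$, which forces $\zeta=-1$ and $e=6$. In particular $p\neq2$. The same conjugation shows that $c^2\neq\id$, so we can fix $N\subseteq M_1\otimes M_2$ as above.

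By the hexagon identity, the double braiding of $M_1\otimes M_2$ with $M_3$ is the product of two operators $u$ and $v$. They are conjugate to the double braidings of $M_1$ and of $M_2$ with $M_3$. Thus $u^6=v^6=\id$ by \eqref{eq:order}. Associativity constraints are scalars on homogeneous objects, and the operators $h_M$ commute up to scalars. Hence $u$ and $v$ are scalar multiples of
\begin{equation*}
(g_3)_{M_1}\otimes\id\otimes(g_1)_{M_3}\qquad\text{and}\qquad\id\otimes(g_3)_{M_2}\otimes(g_2)_{M_3}.
\end{equation*}
So $uv=-vu$ and $(uv)^6=-\id$. It follows that $\id-c^2$ is invertible on $N\otimes M_3$, and that each simple summand $N'$ of $N\otimes M_3$ has $t_{N'}^6=-1$.

By Lemma \ref{lem:subquotient} again, $\NB(N')$ is finite-dimensional. Since $\psi(g_1g_2g_3,g_2,g_3)=-1$, this contradicts Lemma \ref{lem:simple}.
\end{proof}

\begin{theorem}\label{teo:abelian}
Let $G$ be a finite group with $p\nmid|G|$, and let $V\in\cZ(\Vect_G^\omega)$ have abelian support. If $\NB(V)$ is finite-dimensional and $p\nmid\dim\NB(V)$, then $\rH^3(\NB(V))=0$.
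\end{theorem}

\begin{proof}
Let $\Gamma$ be the abelian normal subgroup generated by the support of $V$. Restricting half-braidings gives a braided tensor functor from the objects of $\cZ(\Vect_G^\omega)$ supported on $\Gamma$ to $\cZ(\Vect_\Gamma^\omega)$.

For two such objects, $G$ acts by conjugation on the space of graded linear maps between them. This action is compatible with compositions and tensor products. Its $G$-invariants and its $\Gamma$-invariants are the morphisms in the two centers. Hence the complex of $\NB(V)$ over $G$ is the $G/\Gamma$-invariant part of the complex over $\Gamma$. As $p\nmid|G|$, we may assume that $G=\Gamma$.

By Proposition \ref{pro:diagonal}, $V$ is then a sum of invertible objects, so we have the functor \eqref{eq:Psi}. The lattice $\Lambda_0:=\{\delta\mid\Psi(\Bbbk_\delta)\cong\one\}$ is contained in $\Rad$. Choosing these isomorphisms, we get
\begin{equation*}
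\cZ(\Vect_\Gamma^\omega)(\Psi X,\Psi Y)\cong\bigoplus_{\delta\in\Lambda_0}\Vect_\Lambda^\bq(\Bbbk_\delta\otimes X,Y).
\end{equation*}
Since $\Psi$ is a braided tensor functor, this identification respects the differentials of \ref{claim:complex}. Therefore $\rH^3(\NB(V))\cong\bigoplus_{\delta\in\Lambda_0}\rH^3(B_\bq,\Bbbk_\delta)$, which is zero by Theorem \ref{teo:diagonal}.
\end{proof}

\section{Pointed categories}\label{sec:5}

In order to apply Theorem \ref{teo:abelian} to the quasi-bialgebra of Theorem \ref{teo:reconstruction}, we must know that its associated graded bialgebra is a Nichols algebra. The link between this property and rigidity is due to Meir \cite{Me}.

\begin{proposition}\label{pro:preNichols}
Let $p\nmid|G|$, and let $V\in\cB:=\cZ(\Vect_G^\omega)$ have abelian support. If $R$ is a finite-dimensional pre-Nichols algebra of $V$ and $p\nmid\dim R$, then $R=\NB(V)$.
\end{proposition}

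\begin{proof}
We argue by induction on $\dim R-\dim V$. Suppose that $\mathcal{P}(R)\neq V$. The dual $A:=R^*$ is a local bialgebra. Its associated graded bialgebra $\gr A$ is a pre-Nichols algebra of $W:=\mathcal{P}(R)^*$. The object $W$ has abelian support, and $\dim W>\dim V$. By induction $\gr A=\NB(W)$. By Theorem \ref{teo:abelian}, $\rH^3(\gr A)=0$.

The grading of $R$ makes $A$ and $\gr A$ bialgebras in the category of $\Z$-graded objects of $\cB$. The complex of $\gr A$ in this category is a direct summand of the complex in $\cB$. So Theorem \ref{teo:twisting} applies there, and $A$ is isomorphic to a twist of $\NB(W)$ by an element $J$ of degree zero.

The augmentation ideal lies in strictly negative degrees, whence $J=1$. Thus $A\cong\NB(W)$ and $\mathcal{P}(A)\cong W$. But $\mathcal{P}(A)\cong(R_+/R_+^2)^*\cong V^*$, a contradiction.
\end{proof}

\begin{theorem}\label{teo:main}
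Let $\cC$ be a pointed finite tensor category over an algebraically closed field of characteristic $p$, with $\cC_0=\Vect_G^\omega$. Assume that $p\nmid\FPdim\cC$ and that the elements $g\in G$ with $\Ext^1_\cC(\one,g)\neq0$ commute with each other (e.g. $G$ is abelian). Then there is $V\in\cZ(\cC_0)$ such that $\NB(V)$ is finite-dimensional and
\begin{equation*}
\cC\simeq(\cC_0)_{\NB(V)}
\end{equation*}
as tensor categories. Over the subgroup generated by its support, $V$ is a direct sum of invertible objects.
\end{theorem}

\begin{proof}
The order of $G$ divides $\FPdim\cC$, so $p\nmid|G|$. By Theorem \ref{teo:reconstruction}, $\cC\simeq(\cC_0)_A$ for a local quasi-bialgebra $A$ such that $p\nmid\dim A$ and $V:=I/I^2$ has abelian support. By \ref{claim:modules} and Proposition \ref{pro:preNichols}, $\gr A=\NB(V)$. By Theorems \ref{teo:abelian} and \ref{teo:twisting}, $A$ is isomorphic to a twist of $\NB(V)$. The last assertion follows from Proposition \ref{pro:diagonal}.
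\end{proof}

Let $n$ be a positive integer with $p\nmid n$. Denote by $\mathcal{T}_n(\Bbbk)$ the set of equivalence classes of categories of dimension $n$ which satisfy the hypotheses of Theorem \ref{teo:main}.

\begin{corollary}\label{coro:main}
\begin{enumerate}
\item Every category in $\mathcal{T}_n(\Bbbk)$ is tensor generated by objects of length at most two.
\item $\mathcal{T}_n(\Bbbk)$ is in bijection with the set of equivalence classes of pairs $(\Vect_G^\omega,V)$, where $V\in\cZ(\Vect_G^\omega)$ has abelian support and $|G|\dim\NB(V)=n$. In particular it is finite.
\item For $p>0$, there is a bijection $\mathcal{T}_n(\Bbbk)\cong\mathcal{T}_n(\C)$ which preserves $G$ and the Dynkin diagram of $V$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Modules over $\NB(V)$ are comodules over its dual, which is a Nichols algebra and so is generated in degree one. Every comodule embeds in a sum of comodules $g\otimes\NB(V)^*$. The comodule $\NB(V)^*$ is a quotient of a tensor power of $\one\oplus V^*$, and the latter is a sum of subcomodules of length at most two.

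(2) Every pair gives a category in $\mathcal{T}_n(\Bbbk)$, and all of them arise in this way by Theorem \ref{teo:main}. The pair is recovered from $\cC$, because $V$ represents the functor $\Ext^1_{\cC'}(\one,-)$ on $\cZ(\cC_0)$, where $\cC'$ is as in the proof of Theorem \ref{teo:reconstruction}. Finiteness follows since $\rH^3(G,\Bbbk^\times)$ is finite and $\cZ(\Vect_G^\omega)$ is a fusion category.

(3) Identify the groups of roots of unity of order prime to $p$ in $\Bbbk$ and in $\C$, and call this group $\Omega$. If $p\nmid|G|$, the cohomology of $G$ in positive degrees is the same with coefficients in $\Omega$, in $\Bbbk^\times$ and in $\C^\times$. So the categories $\Vect_G^\omega$, and the tensor equivalences between them, are described over both fields by cochains with values in $\Omega$. Simple objects of the center are irreducible projective representations of centralizers, and these correspond under Brauer characters. Thus the equivalence classes of pairs $(\Vect_G^\omega,V)$ are the same over both fields.

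Suppose that a pair satisfies the conditions in (2) over one of the fields. By Proposition \ref{pro:diagonal}, $V$ is described over both by the same bicharacter $\bq$ with values in $\Omega$. By \eqref{eq:roots}, the admissible bases coincide, as in the proof of Lemma \ref{lem:Serre}. By (W3), over both fields $\dim\NB(V)$ is the product of the orders of $Q(\beta)$, where $\beta$ runs over the positive roots.
\end{proof}

\begin{remark}
Part (1) is the property conjectured in characteristic zero in \cite[Conjecture 5.11.10]{EGNO}.

Now let $\cC$ be the category of comodules over a finite-dimensional pointed Hopf algebra $H$, with abelian group and $p\nmid\dim H$. Then $\omega$ is trivial. By Theorem \ref{teo:main} and \cite{Sch}, $H$ is a cocycle deformation of the bosonization of a Nichols algebra. For $p=0$ this is the content of \cite{An2} and \cite{AGI}. For $p>0$ it is proved in \cite[Theorem 1.2]{X1} when $|G|$ is odd and $p$ avoids a finite set depending on $G$. A proof of generation in degree one for all pointed Hopf algebras of finite dimension in characteristic zero is proposed in \cite{X2}; we have not used it.
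\end{remark}

\section{Examples}\label{sec:6}

The hypothesis of Theorem \ref{teo:main} asks that $p$ divide neither $|G|$ nor $\FPdim\cC/|G|$. We check that both conditions are needed, even for abelian groups and trivial $\omega$.

\subsection{The characteristic divides the length of a projective}

Let $p>0$ and $\cC:=\Rep(\Z/p)$, so that $G$ is trivial. The only Nichols algebra of dimension $p$ in $\Vect$ is $\Bbbk[x]/(x^p)$, with $x$ primitive. If $\cC$ were its category of modules, the group algebra of $\Z/p$ would be isomorphic to a twist of it. A twist does not change the coproduct of a commutative Hopf algebra, and $\Bbbk[x]/(x^p)$ has no non-trivial group-like element. So $\cC$ is not of the form given by the theorem.

\subsection{The characteristic divides the order of the group}

Let $p$ be odd. Let $\cS$ be the category of super vector spaces with an odd operator $x$ of square zero, acting on tensor products as a primitive element. Denote by $\Pi$ the odd line and by $P$ the projective cover of $\one$, which has length two.

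For $t\in\Bbbk$, the operators $J_t:=\id+t\,x\otimes x$ are natural automorphisms of the tensor product. They satisfy the cocycle condition, and $J_tJ_s=J_{t+s}$. Hence the identity functor with tensor structure $J_t$ is a tensor autoequivalence $F_t$, and $t\mapsto F_t$ is an action of the additive group of $\Bbbk$.

Let $D\neq0$ be a finite subgroup of $\Bbbk$, and let $\cC:=\cS\rtimes D$ be the crossed product. It is pointed, with $G=\Z/2\times D$, trivial $\omega$ and $\FPdim\cC/|G|=2$.

\begin{proposition}
There is no tensor functor $F:\cC\to\cC_0$ which is the identity on $\cC_0$. Hence $\cC$ is not the category of modules over a Nichols algebra in $\cZ(\cC_0)$.
\end{proposition}

\begin{proof}
Suppose that $F$ exists, and take $0\neq t\in D$. Conjugation by the invertible object $t$ restricts to $F_t$ on $\cS$, and it is isomorphic to the identity tensor functor on $\cC_0$. So $FF_t\cong F$ as tensor functors on $\cS$. This gives a natural automorphism $u$ of $F|_\cS$ such that
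\begin{equation*}
u_P\otimes u_P=u_{P\otimes P}\circ F(J_t)^{\pm1}.
\end{equation*}
Both $F(P)$ and $F(\Pi\otimes P)$ are isomorphic to $\one\oplus\Pi$, and so all their endomorphisms are diagonalizable. Since $P\otimes P\cong P\oplus(\Pi\otimes P)$, the maps $u_P\otimes u_P$ and $u_{P\otimes P}$ are diagonalizable. By naturality, $u_{P\otimes P}$ commutes with the unipotent map $F(J_t)$. By uniqueness of the Jordan decomposition, $F(J_t)=\id$ on $F(P\otimes P)$. This is impossible, as $F$ is faithful and $x\otimes x\neq0$ on $P\otimes P$.

For the last assertion, note that the forgetful functor $(\cC_0)_{\NB(V)}\to\cC_0$ is a tensor functor which is the identity on $\cC_0$.
\end{proof}

\begin{thebibliography}{EGNO}

\bibitem[AAH]{AAH} N. Andruskiewitsch, I. Angiono, I. Heckenberger, \emph{On finite GK-dimensional Nichols algebras of diagonal type}, Contemp. Math. \textbf{728} (2019).

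\bibitem[An1]{An1} I. Angiono, \emph{Basic quasi-Hopf algebras over cyclic groups}, Adv. Math. \textbf{225} (2010).

\bibitem[An2]{An2} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. \textbf{683} (2013).

\bibitem[AAM]{AAM} I. Angiono, A. Ardizzoni, C. Menini, \emph{Cohomology and coquasi-bialgebras in the category of Yetter-Drinfeld modules}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

\bibitem[AGa]{AGa} I. Angiono, C. Galindo, \emph{Pointed finite tensor categories over abelian groups}, arXiv:1707.05230.

\bibitem[AGI]{AGI} I. Angiono, A. Garc\'ia Iglesias, \emph{Liftings of Nichols algebras of diagonal type II. All liftings are cocycle deformations}, Selecta Math. \textbf{25} (2019).

\bibitem[AKM]{AKM} I. Angiono, M. Kochetov, M. Mastnak, \emph{On rigidity of Nichols algebras}, J. Pure Appl. Algebra \textbf{219} (2015); arXiv:1412.2147.

\bibitem[ABM]{ABM} A. Ardizzoni, M. Beattie, C. Menini, \emph{Gauge deformations for Hopf algebras with the dual Chevalley property}, J. Algebra Appl. \textbf{11} (2012).

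\bibitem[BD]{BD} Yu. Bespalov, B. Drabant, \emph{Hopf (bi-)modules and crossed modules in braided monoidal categories}, J. Pure Appl. Algebra \textbf{123} (1998).

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. \textbf{1} (1990).

\bibitem[EG]{EG} P. Etingof, S. Gelaki, \emph{Liftings of graded quasi-Hopf algebras with radical of prime codimension}, J. Pure Appl. Algebra \textbf{205} (2006).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. \textbf{205}, Amer. Math. Soc., 2015.

\bibitem[GS]{GS} M. Gerstenhaber, S. D. Schack, \emph{Bialgebra cohomology, deformations, and quantum groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{87} (1990).

\bibitem[He]{He} I. Heckenberger, \emph{Lusztig isomorphisms for Drinfel'd doubles of bosonizations of Nichols algebras of diagonal type}, J. Algebra \textbf{323} (2010).

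\bibitem[HS]{HS} I. Heckenberger, H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr. \textbf{247}, Amer. Math. Soc., 2020.

\bibitem[HLYY]{HLYY} H.-L. Huang, G. Liu, Y. Yang, Y. Ye, \emph{On the classification of finite quasi-quantum groups over abelian groups}, arXiv:2403.04455.

\bibitem[JS]{JS} A. Joyal, R. Street, \emph{Braided tensor categories}, Adv. Math. \textbf{102} (1993).

\bibitem[Me]{Me} E. Meir, \emph{Geometric perspective on Nichols algebras}, arXiv:1907.11490.

\bibitem[Sch]{Sch} P. Schauenburg, \emph{Hopf bigalois extensions}, Comm. Algebra \textbf{24} (1996).

\bibitem[Ta]{Ta} R. Taillefer, \emph{Injective Hopf bimodules, cohomologies of infinite dimensional Hopf algebras and graded-commutativity of the Yoneda product}, J. Algebra \textbf{276} (2004).

\bibitem[X1]{X1} R. Xiong, \emph{Pre-Nichols algebras and generation of pointed Hopf algebras in positive characteristic}, arXiv:2610.25242.

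\bibitem[X2]{X2} R. Xiong, \emph{On the Andruskiewitsch--Schneider conjecture}, arXiv:2612.22198.

\end{thebibliography}

\end{document}
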